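\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\Sph{\mathbb{S}}
\def\B{\mathcal{B}}
\def\rad{\operatorname{rad}}
\def\res{\operatorname{res}}
\def\ev{\operatorname{ev}}

\begin{document}
\title{A sharp lower bound for the number of topological Radon pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact minimum number of Radon pairs of a continuous map to
$\Sph^d$ from the $d$-skeleton, or the $(d-1)$-skeleton, of a simplex.
The Upper Bound Theorem for facets of polytopes and the Harary--Hill
formula for the crossing number of $K_n$ are both special cases.
\end{abstract}

\maketitle

\section{Introduction}
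Let $d\ge 1$, $0\le 2k\le d$ and $n\ge d+3$, and let $\varphi$ be a
continuous map from the $(d-k)$-skeleton of the simplex with vertex set
$[n]$ to the sphere $\Sph^d$. A {\it Radon pair} of $\varphi$ is an
unordered pair of disjoint faces of this skeleton that have $d+2$ vertices
between them and whose images meet. Each of the two faces then has at least
$k+1$ vertices. Write $\rad_k(n,d)$ for the least number of Radon pairs
that such a map can have.

This is a relative of colourful simplicial depth, whose minimum was studied
in \cite{DHST06}, shown to be quadratic by Stephen and Thomas \cite{ST08},
and determined by Sarrabezolles \cite{Sar15}. Take vectors $c_1,\dots,c_n$
in general position in $\R^{d+1}$ and give the two points $\pm c_i$ colour
$i$. Any $d+2$ colours carry exactly one antipodal pair of colourful
simplices containing the origin. The pairs in which all signs agree are
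counted by the ordinary simplicial depth of the origin. The pairs in which
each sign occurs more than $k$ times are the Radon pairs of the {\it linear}
map, which sends $i$ to $c_i$ and then projects radially to $\Sph^d$.

By Gale duality, the minimum over linear maps is given for $k=0$ by
McMullen's Upper Bound Theorem \cite{McM70,Wel01}. For general $k$ it is the
subject of a conjecture of Eckhoff, Linhart and Welzl on levels in
arrangements; see \cite{Wag06,SW25}. Among continuous maps the best known
case is $\rad_1(n,2)$, which counts crossings in drawings of $K_n$. The
Harary--Hill conjecture on such drawings was recently proved in
\cite{OAI26}; see also \cite{Bal26}. Its analogue for $d=2k$ is discussed
in \cite{HNS26}.

Put $p=\lfloor (n-d-3)/2\rfloor$ and $q=\lceil (n-d-3)/2\rceil$, and define
\begin{equation}\label{eq:R}
R_k(n,d)=\sum_{t=k+1}^{d+1-k}\binom{p+t}{t}\binom{q+d+2-t}{d+2-t}.
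\end{equation}
The same sum taken over $0\le t\le d+2$ equals $\binom{n}{d+2}$. Our result is
\begin{theorem}\label{th:main}
For $k=0$ and $k=1$, and all $d$ and $n$ as above,
$\rad_k(n,d)=R_k(n,d)$.
\end{theorem}

The number $\binom n{d+2}-R_0(n,d)$ is the number of facets of the cyclic
polytope of dimension $n-d-2$ with $n$ vertices. So the case $k=0$ extends
the Upper Bound Theorem for facets, or equivalently the sharp upper bound on
simplicial depth, from linear to continuous maps.

For $k=1$ the minimum is the same with $\R^d$ in place of $\Sph^d$. Since
\[
R_1(n,2)=\frac14\left\lfloor\frac n2\right\rfloor
\left\lfloor\frac{n-1}2\right\rfloor\left\lfloor\frac{n-2}2\right\rfloor
\left\lfloor\frac{n-3}2\right\rfloor ,
\]
this case extends the Harary--Hill formula to complete complexes of
codimension one in every dimension. For example, it gives the exact minimum
number of pairs of an edge and a disjoint triangle that meet when the
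complete $2$-complex is mapped to $\R^3$; this minimum is
$(\frac58+o(1))\binom n5$. Neither of the two known theorems is used in the
proof.

We expect the formula to hold for all $k$, which would settle the
conjecture of Eckhoff, Linhart and Welzl for vertices of arrangements. We do
not reach this: for $k\ge2$ we prove only $\rad_k(n,d)\le R_k(n,d)$.

\section{Preliminaries}\label{se:prelim}
Throughout, $r=d+1$ and $s=n-r$, so that $p+q=s-2$.

A {\it signed $j$-set} is a pair $\sigma=(\sigma_0,\sigma_1)$ of disjoint
subsets of $[n]$ with $j$ elements in total. We identify it with the face of
the $n$-dimensional cross-polytope with vertices $e_i$ for $i\in\sigma_0$
and $-e_i$ for $i\in\sigma_1$. Its antipode is
$-\sigma=(\sigma_1,\sigma_0)$, and its {\it level} is
$\min(|\sigma_0|,|\sigma_1|)$. For a function $\gamma$ from signed $j$-sets
to $\F_2$, put $\bar\gamma(\tau)=\gamma(-\tau)$. For a signed $(j+1)$-set
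$\sigma$, let $\delta\gamma(\sigma)$ be the sum of $\gamma$ over the facets
of $\sigma$.

\begin{definition}
The function $\gamma$ is {\it odd} if its sum over the $2^j$ signings of
each $j$-subset of $[n]$ is $1$. It is {\it essential} if
$\gamma+\bar\gamma=\delta\gamma'$ for some odd function $\gamma'$ on signed
$(j-1)$-sets.
\end{definition}

If $\gamma$ is essential then $\delta\gamma(-\sigma)=\delta\gamma(\sigma)$,
because $\delta\delta=0$. The following standard argument is all the
topology that we need.

\begin{lemma}\label{le:top}
For every $\varphi$ there is an odd, essential function $\gamma$ on signed
$r$-sets such that $\{\sigma_0,\sigma_1\}$ is a Radon pair whenever $\sigma$
has level greater than $k$ and $\delta\gamma(\sigma)=1$.
\end{lemma}

\begin{proof}
Extend $\varphi$ to a continuous map $\Phi$ from the whole simplex to
$\R^r$. For $x,y$ in disjoint faces of the simplex and $0\le t\le1$, put
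\[
\Psi((1-t)x-ty)=(1-t)\Phi(x)-t\Phi(y).
\]
This is an antipodal map from the boundary of the cross-polytope to $\R^r$.
As $\varphi$ takes unit vectors as values, $\Psi$ has a zero on a signed
$(r+1)$-set of level greater than $k$ only if that set gives a Radon pair.
This property survives small perturbations. So we may take $\Psi$ to be
linear on the simplices of a centrally symmetric subdivision, and generic on
each of them, since none contains two antipodal vertices.

For $j\le r$ and a signed $j$-set $\tau$, let $\gamma_j(\tau)$ be the parity
of the number of points of $\tau$ at which
$\Psi_1=\dots=\Psi_{j-1}=0<\Psi_j$. On a signed $(j+1)$-set $\sigma$, the
conditions $\Psi_1=\dots=\Psi_{j-1}=0\le\Psi_j$ define a compact
$1$-manifold. Counting its endpoints shows that $\delta\gamma_j(\sigma)$ is
the parity of the number of common zeros of $\Psi_1,\dots,\Psi_j$ on
$\sigma$. For $j<r$ this gives
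$\delta\gamma_j=\gamma_{j+1}+\bar\gamma_{j+1}$.

Clearly $\gamma_1$ is odd. If $|T|=j+1$ and $i\in T$, then the sum of
$\gamma_{j+1}$ over the signings of $T$ equals the sum of $\delta\gamma_j$
over those signings with $i\in\sigma_0$. Facets containing $i$ occur twice
in this sum, so what remains is the sum of $\gamma_j$ over the signings of
$T\setminus\{i\}$. Hence every $\gamma_j$ is odd, and $\gamma=\gamma_r$ has
the required properties.
\end{proof}

We next attach a point to each signed set. Let $2\le\rho<n$ and $m=n-\rho$.
Let $K_0$ be a field of characteristic two and $K=K_0(a_{il})$, where the
$a_{il}$, for $i\in[n]$ and $1\le l<\rho$, are independent indeterminates.
On $K^\rho$, with coordinates $\eta,u_1,\dots,u_{\rho-1}$, put
\[
y_i=\eta+\sum_l a_{il}u_l,\qquad P_i=y_i(y_i+1).
\]
For a signed $\rho$-set $\tau$, let $\xi_\tau$ be the point at which $y_i=0$
for $i\in\tau_0$ and $y_i=1$ for $i\in\tau_1$, and let $\Delta_\tau$ be the
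determinant of these $\rho$ linear forms. Sets of level zero give only the
two points $o_0=(0,0,\dots,0)$ and $o_1=(1,0,\dots,0)$. If $\tau$ has
positive level then $u(\xi_\tau)\ne0$, so $P_b(\xi_\tau)\ne0$ for
$b\notin\tau$ by genericity. For a function $\gamma$ on signed $\rho$-sets
and a polynomial $F$, define
\[
\langle F\rangle_\gamma=\sum_{\tau\text{ of positive level}}
\gamma(\tau)\,\omega_\tau F(\xi_\tau),
\qquad
\omega_\tau=\frac1{\Delta_\tau\prod_{b\notin\tau}P_b(\xi_\tau)} .
\]

Let $S(N;\alpha,\alpha')$ be the space of polynomials of degree at most $N$
that vanish to order at least $\alpha$ at $o_0$ and at least $\alpha'$ at
$o_1$. Taking $\eta$, $\eta+1$ and the $u_l$ as homogeneous coordinates, we
see that it has the basis
\begin{equation}\label{eq:basis}
\eta^e(\eta+1)^{e'}u^{w},\qquad e+e'+|w|=N,\quad e\le N-\alpha',\quad
e'\le N-\alpha .
\end{equation}
If $\alpha+\alpha'\le N+1$ then no monomial violates both inequalities, and
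\begin{equation}\label{eq:dim}
\dim S(N;\alpha,\alpha')=\binom{N+\rho}\rho-\binom{\alpha-1+\rho}\rho
-\binom{\alpha'-1+\rho}\rho .
\end{equation}

For $A\subset[n]$ with $|A|=\rho-1$, let $v_A$ be the vector of maximal
minors of the forms $y_i$, $i\in A$. The product $\prod_{b\notin A}y_b$ is
non-zero at $v_A$ and zero at every other $v_{A'}$. A count of dimensions
gives the following {\it interpolation property}: these products are a basis
of the forms of degree $m+1$, and a form of degree at most $m+1$ that
vanishes at every $v_A$ is zero. This uses only that any $\rho$ of the $n$
linear forms are independent.

The heart of the paper is the next lemma. Its proof is in
Section~\ref{se:lemma}.

\begin{lemma}\label{le:key}
Let $\gamma$ be an essential function on signed $\rho$-sets, and put
$\alpha=\lceil m/2\rceil$ and $\alpha'=m+1-\alpha$. If
$f\in S(m;\alpha,\alpha')$ and $\langle fg\rangle_\gamma=0$ for all
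$g\in S(m;\alpha',\alpha)$, then $f=0$.
\end{lemma}

\section{Proof of Theorem~\ref{th:main}}
For the upper bound, take the linear map given by
$c_i=(-1)^i(1,i,\dots,i^d)$. In the linear dependence on
$i_1<\dots<i_{d+2}$, the coefficient of $c_{i_j}$ has sign $(-1)^{i_j-j}$.
The numbers $i_j-j$ form an arbitrary weakly increasing sequence in
$\{0,\dots,s-1\}$, a set with $p+1$ odd and $q+1$ even elements. The number
of sequences with $t$ odd terms is the term of (\ref{eq:R}) with index $t$.
So this map has $R_k(n,d)$ Radon pairs, for every $k$. When $k\ge1$ its
image misses a point, and it can be regarded as a map to $\R^d$.

For the lower bound, fix $\varphi$ and take $\gamma$ from
Lemma~\ref{le:top}.

\medskip\noindent{\it The case $k=0$.}
Choose one member of each antipodal pair in the support of $\delta\gamma$,
and let $\chi$ be the indicator function of the chosen sets. Then
$\chi+\bar\chi=\delta\gamma$, so $\chi$ is essential. Apply
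Lemma~\ref{le:key} with $\rho=r+1$, where $\alpha=p+1$ and $\alpha'=q+1$. It
shows that no non-zero element of $S(s-1;p+1,q+1)$ vanishes at $\xi_\sigma$
for all chosen $\sigma$ of positive level. These $\sigma$ give distinct
Radon pairs. By (\ref{eq:dim}), their number is at least
\[
\binom n{r+1}-\binom{p+r+1}{r+1}-\binom{q+r+1}{r+1}=R_0(n,d).
\]

\medskip\noindent{\it The case $k=1$.}
Here $r\ge3$. It is enough to treat even $s$. Indeed, if $s$ is odd, then
pairing the terms $t$ and $d+2-t$ in (\ref{eq:R}) gives
$R_1(n,d)=\frac n{s-1}R_1(n-1,d)$. Each Radon pair survives $s-1$ of the $n$
deletions of a vertex, so the bound for $n$ follows from the bound for
$n-1$.

Let $s=2h$, so that $p=q=h-1$. Let $V$ be the set of signed $(r+1)$-sets
$\sigma$ of level at least two with $\delta\gamma(\sigma)=1$. We must show
that $|V|\ge2R_1(n,d)$. We will apply Lemma~\ref{le:key} with $\rho=r$ to
linear forms depending on a parameter $z$, chosen so that the elements of
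$V$ appear as poles.

Let $L=\F_2(t_i,g_{il})$, with independent indeterminates $t_i$ and $g_{il}$
for $i\in[n]$ and $2\le l<r$. For $x=(x_0,\dots,x_{r-1})$ put
\[
\ell_i(x)=t_ix_0+x_1+\sum_{l\ge2}g_{il}x_l,\qquad
\beta=\beta(z)=(1,z,0,\dots,0),
\]
so that $\ell_i(\beta)=z+t_i$. Over $K=L(z)$, the substitution
$x=\eta\beta+(0,u_1,\dots,u_{r-1})$ gives $\ell_i=(z+t_i)y_i$, where
\[
a_{i1}=\frac1{z+t_i},\qquad a_{il}=\frac{g_{il}}{z+t_i}\quad(l\ge2).
\]
These elements are algebraically independent over $K_0=\F_2(z)$ and generate
$K$ over it. So we are in the setting of Section~\ref{se:prelim}, with $o_0$
and $o_1$ the points $x=0$ and $x=\beta$.

For $F\in L[x,z]$, let $\deg F$ be the total degree. Say that $F$ has {\it
multiplicity} $\mu$ if all monomials of both $F(x,z)$ and $F(x+\beta,z)$
have degree at least $\mu$ in $x$. Call $F$ {\it adjoint} if $\ell_i(x)$
divides $F(x,t_i)$ for every $i$. Put
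\[
\Theta(F)=\langle F\rangle_\gamma\Big/\prod_{i=1}^n(z+t_i)^2\ \in L(z).
\]

\begin{lemma}\label{le:poles}
There are points $(x_\sigma,z_\sigma)\in L^{r+1}$ and non-zero constants
$\kappa_\sigma\in L$, for $\sigma\in V$, such that every adjoint $F$ of
multiplicity $s+1$ satisfies
\[
\Theta(F)=\sum_{\sigma\in V}\frac{\kappa_\sigma F(x_\sigma,z_\sigma)}
{z-z_\sigma}+(\text{a polynomial in }z).
\]
Moreover, as a rational function, $\Theta(F)$ has degree at most
$\deg F-r-2s$.
\end{lemma}

\begin{proof}
Let $\tau$ be a signed $r$-set of positive level. In the coordinates $x$,
the point $\xi_\tau$ is the solution $x_\tau(z)$ of $\ell_i(x)=0$ for
$i\in\tau_0$ and $\ell_i(x+\beta)=0$ for $i\in\tau_1$. Its entries have
degree at most one in $z$. The contribution of $\tau$ to $\Theta(F)$ is
$\gamma(\tau)$ times
\begin{equation}\label{eq:term}
\frac{F(x_\tau,z)}{\det(\ell_i)_{i\in\tau}\ \prod_{i\in\tau}(z+t_i)\
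\prod_{b\notin\tau}\ell_b(x_\tau)\,\ell_b(x_\tau+\beta)} .
\end{equation}
Writing $\ell_b=\sum_{i\in\tau}\lambda_{bi}\ell_i$, we have
\[
\ell_b(x_\tau)=\sum_{i\in\tau_1}\lambda_{bi}(z+t_i),\qquad
\ell_b(x_\tau+\beta)=\sum_{i\in\tau_0}\lambda_{bi}(z+t_i).
\]
Apart from the relations $\sum_i\lambda_{bi}=1$, the $\lambda_{bi}$ are
algebraically independent over the coefficients of the $\ell_i$ with
$i\in\tau$. So each of these $2s$ factors has degree exactly one, which
gives the degree bound. It also follows that the factors which are sums of
two or more terms have roots that differ from each other and from the $t_i$,
$i\in\tau$.

The term (\ref{eq:term}) has no pole at $t_i$ for $i\in\tau$. If $i$ is not
alone on its side of $\tau$, the denominator has a simple zero there. The
numerator vanishes too, as $\ell_i(x_\tau(t_i))=0$ and $F$ is adjoint. If
$i$ is alone, the denominator has a zero of order $s+1$. In that case
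$x_\tau$ or $x_\tau+\beta$ is $z+t_i$ times a constant vector, so the
numerator also vanishes to order at least $s+1$.

The other zeros of the denominator are simple, and correspond to the signed
$(r+1)$-sets $\sigma\supset\tau$ of level at least two. At the zero
corresponding to $\sigma$, the point $(x_\tau,z)$ is the unique common zero
$(x_\sigma,z_\sigma)$ of the $r+1$ affine functions $\ell_i(x)$,
$i\in\sigma_0$, and $\ell_i(x+\beta)$, $i\in\sigma_1$. Their Jacobian
$J_\sigma$ is $\det(\ell_i)_{i\in\tau}$ times the slope of the vanishing
factor. So the residue of (\ref{eq:term}) is
$\kappa_\sigma F(x_\sigma,z_\sigma)$, where
\[
\kappa_\sigma^{-1}=J_\sigma\prod_{i\in\sigma}(z_\sigma+t_i)
\prod_{b\notin\sigma}\ell_b(x_\sigma)\,\ell_b(x_\sigma+\beta(z_\sigma)).
\]
This does not depend on $\tau$. Every facet of $\sigma$ has positive level,
so in the sum over $\tau$ this residue occurs with coefficient
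$\delta\gamma(\sigma)$.
\end{proof}

We now construct two spaces of polynomials. Let $X$ consist of the
polynomials in $L[x,z]$ of degree at most $s-1$ and multiplicity $h$. For
$D\ge e-1$, the number of monomials of total degree at most $D$ and of
degree at most $e$ in $x$ is
\[
M(e,D)=(D+1)\binom{e+r}r-r\binom{e+r}{r+1}.
\]
We have $M(s,s-1)=\binom n{r+1}$, while
\[
M(p,s-1)=\binom{p+r+1}{r+1}+(p+1)\binom{p+r}r
\]
is the sum of the terms $t=0,1$ omitted from (\ref{eq:R}). Counting
conditions gives
\begin{equation}\label{eq:X}
\dim X\ge M(s,s-1)-2M(p,s-1)=R_1(n,d).
\end{equation}

Let $\B$ be the free $L[z]$-module of adjoint polynomials of multiplicity
$h+1$ whose degree in $x$ is at most $s+1$. Let $\B_D$ be its subspace of
elements of total degree at most $D$. Every multiple of $\prod_i(z+t_i)$ is
adjoint, so $\B$ spans $S(s+1;h+1,h+1)$ over $K$. By (\ref{eq:dim}), its
rank is $N=\binom{n+1}r-2\binom{h+r}r$.

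Choose a basis $B_1,\dots,B_N$ of $\B$ for which the sum of the degrees
$D_j=\deg B_j$ is least. The top homogeneous parts of the $B_j$ are
independent over $L[z]$, since a homogeneous relation among them, divided by
the largest possible power of $z$, would let us lower some $D_j$. Hence
\[
\dim\B_D=\sum_j(D+1-D_j)_+ ,
\]
where $c_+=\max(c,0)$. On the other hand, the hyperplane $\ell_i=0$ contains
both $0$ and $\beta(t_i)$. So (\ref{eq:dim}), in dimension $r-1$, bounds the
number of further conditions imposed by adjointness at $t_i$ once the
multiplicity conditions hold. For large $D$ this gives
\[
\dim\B_D\ge M(s+1,D)-2M(p+1,D)
-n\left(\binom n{r-1}-2\binom{p+r}{r-1}\right).
\]
Both $\sum_j(D+1-D_j)$ and the right side are linear in $D$ with slope $N$,
so the inequality between them also holds at $D=n-1$. By Pascal's rule,
$M(e+1,n-1)-n\binom{e+r}{r-1}=M(e,s-1)$. Using this with $e=s$ and $e=p$, we
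obtain
\begin{equation}\label{eq:B}
\sum_j(n-D_j)\ge R_1(n,d).
\end{equation}

Let $\ev(F)=(F(x_\sigma,z_\sigma))_{\sigma\in V}\in L^V$. We make three
observations.

First, {\it $\ev(X)$ and $\ev(\B_{n-1})$ are orthogonal} for the
non-degenerate bilinear form with diagonal entries $\kappa_\sigma$. Indeed,
for $f\in X$ and $g\in\B_{n-1}$, the product $fg$ is adjoint, of
multiplicity $s+1$ and of degree at most $r+2s-2$. By Lemma~\ref{le:poles},
$\Theta(fg)$ has degree at most $-2$, so its residues sum to zero.

Second, {\it the kernel of $\ev$ on $X$ has dimension at most
$\sum_j(D_j-n)_+$.} If $f$ is in this kernel, then $\Theta(fB_j)$ is a
polynomial of degree less than $D_j-n$ by Lemma~\ref{le:poles}. So it is
enough to show that $f=0$ when all these polynomials vanish. In that case
$\langle fg\rangle_\gamma=0$ for all $g\in S(s+1;h+1,h+1)$. This space
contains $(\eta+1)S(s;h+1,h)$, and $(\eta+1)f\in S(s;h,h+1)$.
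Lemma~\ref{le:key} gives $(\eta+1)f=0$.

Third, {\it $\ev$ is injective on $\B_{n-1}$.} Let $g\in\B_{n-1}$, and let
$g^*$ be its part of degree $s+1$ in $x$. Then $g^*$ is adjoint and has
degree at most $r-2$ in $z$. If $v\in L^r$ is a zero of $r-1$ of the forms
$\ell_i$, then $g^*(v,z)$ has $r-1$ roots $t_i$ and so is zero. By the
interpolation property $g^*=0$. Thus $g\in S(s;h+1,h+1)$.

Now suppose that $\ev(g)=0$. Let $H$ be the product of a monomial of degree
$h$ in the coordinates of $x$ and a monomial of degree $h$ in the
coordinates of $x+\beta$. By Lemma~\ref{le:poles}, $\Theta(gH)$ is a
polynomial of negative degree, so $\langle gH\rangle_\gamma=0$. Over $K$,
the functions $\eta,u_l$ are linear forms in $x$, and the functions
$\eta+1,u_l$ are linear forms in $x+\beta$. By (\ref{eq:basis}), the
products $H$ therefore span $S(s;h,h)$, which contains $S(s;h+1,h)$.
Lemma~\ref{le:key} gives $g=0$.

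Combining the three observations with (\ref{eq:X}) and (\ref{eq:B}), we get
\begin{align*}
|V|&\ge\dim X-\sum_j(D_j-n)_+ +\sum_j(n-D_j)_+\\
&=\dim X+\sum_j(n-D_j)\ \ge\ 2R_1(n,d),
\end{align*}
which proves the theorem.

\begin{remark}
For fixed $d$ and large $n$, the ratio $\rad_k(n,d)/\binom n{d+2}$ tends to
$1-2^{-d-1}$ when $k=0$ and to $1-(d+3)2^{-d-1}$ when $k=1$. Thus linear
maps given by uniformly random points of the sphere are asymptotically
optimal among all continuous maps. For $k=0$, their optimality among linear
maps is the theorem of Wagner and Welzl \cite{WW01}.
\end{remark}

\begin{remark}
The step from $k=0$ to $k=1$ uses the non-degeneracy in Lemma~\ref{le:key},
which is stronger than the count it implies. To continue to $k=2$ in the
same way one would need a version of that lemma involving only sets of level
at least two. We have not been able to prove one.
\end{remark}

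\subsection{Proof of Lemma~\ref{le:key}}\label{se:lemma}
Write $\langle F\rangle$ for $\langle F\rangle_\gamma$. Suppose that some
non-zero $f$ satisfies the hypothesis, and choose one of largest degree. We
will show that its degree can be neither equal to $m$ nor less than $m$.

The squarefree monomials in the $a_{il}$ are a basis of $K$ over the field
$K'=K_0(a_{il}^2)$, which contains every square in $K$. For
$A=\{i_1<\dots<i_{\rho-1}\}$, let $C_A:K\to K'$ take the coefficient of
$a_{i_1,1}a_{i_2,2}\cdots a_{i_{\rho-1},\rho-1}$. For a polynomial $F$,
write $\bar F(\eta,u)=F(\eta+1,u)$.

\medskip
Suppose first that $\deg f=m$, and let $f^*$ be the top homogeneous part of
$f$. Put $F=f\bar f$. Since $\bar f\in S(m;\alpha',\alpha)$, we have
$\langle F\rangle=0$. Now $\xi_{-\tau}=\xi_\tau+o_1$,
$\omega_{-\tau}=\omega_\tau$ and $\bar F=F$. Inserting the factor
$1=\eta(\xi_\tau)+\eta(\xi_{-\tau})$ and writing
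$\gamma+\bar\gamma=\delta\gamma'$ with $\gamma'$ odd, we find
\[
\langle F\rangle=\sum_\tau(\gamma+\bar\gamma)(\tau)\,\omega_\tau\,
(\eta F)(\xi_\tau)
=\sum_\nu\gamma'(\nu)\sum_{\tau\supset\nu}\omega_\tau\,(\eta F)(\xi_\tau).
\]
Here $\nu$ runs over all signed $(\rho-1)$-sets, and $\tau$ has positive
level.

Let $\nu$ be a signing of $A$. Its equations define a line
$\xi+\theta v_A$. Restrict $\eta F/\prod_{b\notin A}P_b$ to this line, as a
function of $\theta$. At $\xi_\tau$, for $\tau\supset\nu$ of positive level,
the denominator has a simple zero and the residue is
$\omega_\tau(\eta F)(\xi_\tau)$. The only other possible zeros of the
denominator are at $o_0$ and $o_1$. They have order $m+1=\alpha+\alpha'$ and
are cancelled by $F$. The denominator has degree $2m+2$ and the numerator
has degree at most $2m+1$. So the sum of the residues is the ratio of the
coefficients in these two degrees, which depends only on $A$. As $\gamma'$
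is odd,
\[
0=\langle F\rangle=\sum_{|A|=\rho-1}\eta(v_A)
\left(\frac{f^*(v_A)}{\prod_{b\notin A}y_b(v_A)}\right)^2 .
\]
Now $\eta(v_A)=\det(a_{il})_{i\in A}$, so $C_{A'}(\eta(v_A))$ is $1$ if
$A'=A$ and $0$ otherwise. Applying $C_A$ shows that $f^*(v_A)=0$ for every
$A$. By the interpolation property $f^*=0$, a contradiction.

\medskip
Suppose next that $\deg f<m$. For $|A|=\rho-1$, there are unique polynomials
$G_A$ and $G'_A$ with
\[
\prod_{b\notin A}(y_b^2+\eta)=G_A^2+\eta\,{G'_A}^2 .
\]
Expanding the product shows that $G_A$ has top homogeneous part
$\prod_{b\notin A}y_b$, and that $G_A$ and $G_A'$ vanish at $o_0$ to orders
at least $(m+1)/2$ and $m/2$ respectively. The product is unchanged by
$\eta\mapsto\eta+1$, so $G_A=\bar G_A+\bar G'_A$. Thus $G_A$ vanishes at
$o_1$ to order at least $m/2$, and $G_A\in S(m+1;\alpha',\alpha)$. By the
interpolation property, this space is spanned by $S(m;\alpha',\alpha)$
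together with the $G_A$.

We claim that, for every $\tau$ of positive level,
\begin{equation}\label{eq:square}
C_A\bigl(\omega_\tau\,\eta(\xi_\tau)\bigr)
=\bigl(\omega_\tau\,G_A(\xi_\tau)\bigr)^2 .
\end{equation}
Assume this for the moment. Since $\deg f<m$ and
$\alpha\le\alpha'\le\alpha+1$, we have $\eta f\in S(m;\alpha',\alpha)$, and
so $\langle\eta f^2\rangle=0$. The map $C_A$ is linear over squares and
$\gamma$ takes values in $\F_2$, so (\ref{eq:square}) gives
\[
\langle fG_A\rangle^2=C_A\bigl(\langle\eta f^2\rangle\bigr)=0 .
\]
Hence $\langle fg\rangle=0$ for all $g\in S(m+1;\alpha',\alpha)$, and in
particular for all $g\in\eta\,S(m;\alpha',\alpha)$. So $\eta f$, which lies
in $S(m;\alpha,\alpha')$, also satisfies the hypothesis of the lemma. This
contradicts the choice of $f$.

\medskip
It remains to prove (\ref{eq:square}). Let $P=\prod_{i=1}^nP_i$, and use the
coordinates $w_i=y_i+y_i(\xi_\tau)$, $i\in\tau$, centred at $\xi_\tau$.
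Since $P$ is $\prod w_i$ times a polynomial that does not vanish at
$\xi_\tau$, every $H\in K[\eta,u][1/P]$ has a Laurent expansion in the
$w_i$. Let $[H]$ be its coefficient of $\prod w_i^{-1}$, and put
$\res H=[H]/\Delta_\tau$. For a polynomial $F$ we have
$\res(F/P)=\omega_\tau F(\xi_\tau)$. We need two properties of $\res$.

The first is that $\res$ commutes with each
$\partial=\partial/\partial a_{jl}$, taken with $\eta$ and $u$ held fixed.
Indeed, $\partial=\partial_0+\sum_i(\partial w_i)\,\partial/\partial w_i$,
where $\partial_0$ differentiates the Laurent coefficients. The bracket of a
derivative with respect to $w_i$ is zero, and
$\sum_i\frac{\partial}{\partial w_i}(\partial w_i)
=\partial\Delta_\tau/\Delta_\tau$ by Jacobi's formula. Therefore
\[
[\partial H]=\partial[H]-[H]\,\partial\Delta_\tau/\Delta_\tau
=\Delta_\tau\,\partial(\res H).
\]

The second is that
\[
\res(u_1\cdots u_{\rho-1}H^2)=0,\qquad
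\res(\eta u_1\cdots u_{\rho-1}H^2)=(\res H)^2 .
\]
All exponents in $H^2$ are even, so only those monomials of the other factor
that are odd in every $w_i$ can contribute. The product
$u_1\cdots u_{\rho-1}$ has degree less than $\rho$ and contains none. The
product $\eta u_1\cdots u_{\rho-1}$ contains only $\prod w_i$. Its
coefficient is the permanent of the inverse of the matrix of the forms
$y_i$, $i\in\tau$. In characteristic two this is the determinant
$1/\Delta_\tau$, and the formula follows.

Now $C_A$ is a composition of one operator for each variable $a=a_{jl}$:
this is $H\mapsto\partial H/\partial a$ if $a$ occurs in the monomial
defining $C_A$, and $H\mapsto\partial(aH)/\partial a$ otherwise. So $C_A$
extends to $K[\eta,u][1/P]$, is linear there over squares and over
$K'[\eta,u]$, and commutes with $\res$. From
$P_i=(y_i^2+\eta)+\sum_la_{il}u_l$ we read off
\[
C_A(P)=u_1\cdots u_{\rho-1}\prod_{b\notin A}(y_b^2+\eta).
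\]
Writing $\eta/P=\eta P/P^2$, we conclude that
\[
C_A\Bigl(\res\frac\eta P\Bigr)
=\res\frac{\eta u_1\cdots u_{\rho-1}\,(G_A^2+\eta\,{G'_A}^2)}{P^2}
=\Bigl(\res\frac{G_A}P\Bigr)^2 ,
\]
which is (\ref{eq:square}).

\section{Acknowledgments}
The idea of bounding the number of crossings by evaluating spaces of
polynomials at them, and of using orthogonality to double the resulting
count, comes from the proof of the Harary--Hill conjecture in \cite{OAI26}.
Differentiating with respect to generic coefficients in characteristic two
is the anisotropy method of Papadakis and Petrotou \cite{PP20}, developed
further in \cite{APP21}. The residue computation behind (\ref{eq:square}) is
an instance of the Cartier operator. The connection between the Upper Bound
Theorem and crossing numbers is due to Wagner \cite{Wag06}, and the extremal
vectors are the cocyclic configuration used in \cite{SW25}.

\end{document}
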